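# Seshadri constants at every point of a blown-up plane, and Nagata's inequality in small codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_r$ be the blow-up of the complex projective plane at $r\ge 150\,000$ very general points. We prove that, for $\sqrt r<\mu\le\sqrt{r+1}$, the class $\mu H-\sum E_i$ has Seshadri constant $\sqrt{\mu^2-r}$ at *every* point of $X_r$. In particular, global Seshadri constants of $X_r$ can be irrational. Farnik, Hanumanthu, Huizenga, Schmitz and Szemberg had derived this from a conjectural strengthening of the Segre–Harbourne–Gimigliano–Hirschowitz (SHGH) conjecture. The same method shows that configurations of $r$ points violating Nagata's inequality occur only in codimension at least a constant times $r^{1/14}$.

## 1. Introduction through an example

Let $X_r$ be the blow-up of $\mathbb P^2$ at points $p_1,\dots,p_r$ that are very general, meaning that their coordinates are algebraically independent over $\mathbb Q$. For an ample class $L$ and a point $x\in X_r$, the Seshadri constant
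$$\varepsilon(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC}$$
is at most $\sqrt{L^2}$. The global constant $\varepsilon(L)$ is the infimum of $\varepsilon(L,x)$ over all $x$.

Take $r=160\,000$ and $L=400\,001H-1000\sum E_i$, so that $L^2=800\,001$ is not a square. We claim that $\varepsilon(L,x)=\sqrt{800\,001}$ for every $x$.

Suppose that $x$ is not on an exceptional curve, and make it the origin of coordinates $X,Y$. Put $d=400.001$ and $m=\sqrt{0.800001}$, and consider the trapezoid
$$P=\{(a,b):\ a,b\ge0,\ m\le a+b\le d\}.$$
We must show that no nonzero polynomial with exponents in $kP$ has multiplicity greater than $k$ at all the $p_i$. Twice the area of $P$ is exactly $r$, so there is no room to spare.

If $x$ were independent of the $p_i$, we could move these points at will. But $x$ is chosen after them. Once it is the origin, the coordinates $(X_i,Y_i)$ of the $p_i$ may satisfy two relations, and a degeneration has to respect these.

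For instance, let $x$ be the intersection of the lines $p_1p_2$ and $p_3p_4$. The relations are $X_1Y_2=X_2Y_1$ and $X_3Y_4=X_4Y_3$. Divide the indices into three large groups, with $2,4\in G_0$, $1\in G_1$ and $3\in G_2$. Start from points with no relations, and multiply the $Y$-coordinates in $G_j$ by $t^{j+1}$. Then satisfy the two relations by multiplying all the $X$-coordinates in $G_1$ by one scalar, and all those in $G_2$ by another.

Each group taken alone is still very general. As $t\to0$, the groups move at different speeds, and the problem splits into three problems on three pieces of $P$, one for each group. In these three problems the points are free.

We show that a similar choice of groups exists whatever the relations are. For $r\ge150\,000$ and $\mu>\sqrt r$, this gives (Theorem 12)
$$\varepsilon\Big(\mu H-\sum E_i\Big)=\min\big(1,\sqrt{\mu^2-r}\big).\tag{1}$$
The method also tolerates $c$ arbitrary relations, provided $r$ is large compared with $c^{14}$. Nagata's inequality $\sqrt r\,\deg C\ge\sum\operatorname{mult}_{p_i}C$ then holds at the very general point of every subvariety of codimension $c$ in the space of $r$ distinct points (Theorem 13). Some bound on $c$ is necessary, since $\lfloor\sqrt r\rfloor+1$ collinear points violate the inequality.

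Irrational Seshadri constants at a very general point of $X_r$ were first obtained conditionally, in [DKMS] and [HH]. Nagata's conjecture has since been proved by OpenAI [O1], and unconditional irrational constants appear in [LU1] and [R]. These values at very general points do not determine the infimum over all points. Formula (1) is derived for $r\ge14$ in [FHHSS] from a strong form of the SHGH conjecture, and the results on arbitrary points in [J] assume the same conjecture. We know of no earlier unconditional example of an irrational global constant on a rational surface. The range $14\le r<150\,000$ remains open.

That strong form fails as stated in [J, Conjecture 2.8]. It asserts that a curve in $|dH-\sum m_iE_i|$ with a point of multiplicity $t$ is non-reduced whenever
$$\tbinom{d+2}2-\sum\tbinom{m_i+1}2\le\max\big(\tbinom{t+1}2-2,\,0\big).$$
In the pencil of cubics through $p_1,\dots,p_8$, take the three members through $p_9$, $p_{10}$ and $p_{11}$. Their union is reduced and has a triple point at the ninth base point, although $55-48-3=\binom42-2$. This example says nothing about irreducible curves.

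Our proof is self-contained, but several of its tools are borrowed. Degenerating to the normal bundle of an elliptic curve, replacing theta functions by monomials, and compressing exponents come from [O1, O2, O3]; see also [T], [B] and [LU2]. Letting points approach a divisor at different speeds, and reading the limit slice by slice, is the differential Horace technique of [AH] and [E]. Cutting a set of monomials into pieces follows [Du] and [Dr]. What we add is the treatment of relations in Section 4, and an induction in Section 3 that handles polygons with arbitrary real vertices.

Section 2 relates polygons to linear systems. Section 3 solves the interpolation problem for a large polygon and free points. The theorems are stated and proved in Section 4.

## 2. Polygons and linear systems

### 2.1. Definition of full polygons

A *polygon* is a compact convex polygon in $\mathbb R^2$ with non-empty interior and arbitrary real vertices. We write $|P|$ for twice its area, $\Delta$ for the triangle with vertices $(0,0),(1,0),(0,1)$, and $T=(\mathbb C^*)^2$. For a bounded set $S\subset\mathbb R^2$, let $\mathcal M(S)$ be the span of the monomials $X^aY^b$ with $(a,b)\in S\cap\mathbb Z^2$.

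**Definition 1.** A finite-dimensional space of holomorphic functions on a connected complex surface is *$(r,n)$-effective* if, for any $r$ points, some nonzero member has multiplicity at least $n$ at each of them.

This says that certain minors of a matrix of derivatives vanish identically. The property can therefore be tested on any non-empty open subset. It is preserved by coordinate changes, by multiplication by a unit, and by enlarging the space. It also passes to limits: if bases of effective spaces converge uniformly on an open set to linearly independent functions, these functions span an effective space.

**Definition 2.** A polygon $P$ is *full* if $r=|P|$ is an integer and $\mathcal M(kP)$ is not $(r,n)$-effective for any real $k>0$ and any integer $n>k$.

**Lemma 3.** *Let $r=|P|$ be an integer.*

*(a) Suppose there is a constant $C$ such that $n\le k+C$ whenever $\mathcal M(kP)$ is $(r,n)$-effective. Then $P$ is full.*

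*(b) Fullness is invariant under $GL_2(\mathbb Z)$ and under real translations.*

*(c) If $P$ is full and $q_1,\dots,q_r\in T$ are very general, then no nonzero member of $\mathcal M(kP)$ has multiplicity greater than $k$ at all the $q_i$.*

*Proof.* Taking $N$-th powers turns an $(r,n)$-effective $\mathcal M(kP)$ into an $(r,Nn)$-effective $\mathcal M(NkP)$. This gives (a).

In (b), the group $GL_2(\mathbb Z)$ acts by automorphisms of $T$. For translations, choose $C$ such that $CP$ contains a translate of $[0,1]^2$. Every real translate of $kP$ lies in an integer translate of $(k+C)P$, so (a) applies.

Part (c) holds because the minors are Laurent polynomials with integer coefficients. ∎

### 2.2. Sliding slices. Cutting a polygon

Slide the horizontal chords of $P$ until their left ends lie on the line $a=0$, and call the resulting polygon $P^{\leftarrow}$. Define $P^{\downarrow}$ similarly, with vertical chords and the line $b=0$. Put $P^*=(P^{\downarrow})^{\leftarrow}$. These operations preserve area.

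They do not increase the number of vertices. Indeed, $P$ and $P^\downarrow$ have equally many vertices at each extreme abscissa, and every other vertex of $P^\downarrow$ has the abscissa of a vertex of $P$. In particular, the number drops if $P$ has a vertical diagonal.

**Lemma 4.** *If $P^\leftarrow$, $P^\downarrow$ or $P^*$ is full, then $P$ is full.*

*Proof.* It suffices to treat $P^\leftarrow$. The space $\mathcal M(kP)$ has a basis of functions $X^{a_b}(X-1)^aY^b$, where $a_b$ is the least exponent in row $b$, and the pairs $(a,b)$ are distinct points of $kP^\leftarrow$. Substitute $X=1+tX'$, divide by $t^a$, and let $t\to0$. The limits are the monomials $X'^aY^b$. ∎

Let $\mathbb K$ be the field of Hahn series in $t$, with complex coefficients and real exponents. It is algebraically closed. For a nonzero Laurent polynomial $F=\sum f_{ab}X^aY^b$ over $\mathbb K$ and $w=(w',w'')\in\mathbb R^2$, put
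$$v_w(F)=\min\,(\operatorname{val}f_{ab}+w'a+w''b).$$
Let $\operatorname{in}_wF$ be the reduction to $\mathbb C$ of $t^{-v_w(F)}F(t^{w'}X,t^{w''}Y)$. If $F$ has multiplicity at least $n$ at a point whose coordinates have valuations $w$ and leading coefficients $q\in T$, then $\operatorname{in}_wF$ has multiplicity at least $n$ at $q$.

Given distinct $w_1,\dots,w_l\in\mathbb R^2$ and real numbers $\gamma_1,\dots,\gamma_l$, define the *cells*
$$P_j=\{\alpha\in P:\ \langle w_j,\alpha\rangle+\gamma_j\le\langle w_i,\alpha\rangle+\gamma_i\ \text{ for all } i\}.$$
A cell has at most $l-1$ more vertices than $P$.

**Lemma 5.** *(a) Given positive numbers $r_j$ with sum $|P|$, one can choose the $\gamma_j$ so that $|P_j|=r_j$.*

*(b) For every nonzero $F\in\mathcal M(kP)\otimes\mathbb K$, there is a $j$ with $\operatorname{in}_{w_j}F\in\mathcal M(kP_j)$.*

*(c) If a line cuts $P$ into two full polygons, then $P$ is full.*

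*Proof.* Part (a) is classical [AHA]. The function
$$\gamma\mapsto2\int_P\min_j\big(\langle w_j,\alpha\rangle+\gamma_j\big)\,d\alpha-\sum r_j\gamma_j$$
has partial derivatives $|P_j|-r_j$. It is unchanged by adding a constant to all the $\gamma_j$, and tends to $-\infty$ as $\max\gamma_j-\min\gamma_j\to\infty$. Take a point where it is maximal.

For (b), choose $j$ minimizing $v_{w_j}(F)+k\gamma_j$. If $\alpha$ is an exponent of $\operatorname{in}_{w_j}F$, then for all $i$
$$\operatorname{val}f_\alpha+\langle w_j,\alpha\rangle+k\gamma_j\le v_{w_i}(F)+k\gamma_i\le\operatorname{val}f_\alpha+\langle w_i,\alpha\rangle+k\gamma_i .$$
Hence $\alpha\in kP_j$.

For (c), write the two pieces as cells $P_1,P_2$. For $j=1,2$, take $|P_j|$ points with valuations $w_j$ and very general leading coefficients. If $\mathcal M(kP)$ is $(|P|,n)$-effective, some nonzero $F$ over $\mathbb K$ has multiplicity at least $n$ at all these points. Part (b) and Lemma 3(c) give $n\le k$. ∎

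**Lemma 6.** *A polygon $Q\subset[0,D]^2$ contains a translate of $\frac{|Q|}{4D}\Delta$.*

*Proof.* The set of $\alpha\in Q$ with $\alpha+(\lambda,0)\notin Q$ has area at most $\lambda D$, and likewise for $(0,\lambda)$. If $2\lambda D<|Q|/2$, some $\alpha\in Q$ lies in neither set, and then $\alpha+\lambda\Delta\subset Q$. The limiting case follows by compactness. ∎

## 3. Elliptic curves and shears

Put $\rho(v)=\min(2^{v-1},\,512v^5)$. This section proves the following statement.

**Proposition 7.** *Let $P$ be a polygon with at most $v$ vertices, such that $|P|$ is an integer. If $P$ contains a translate of $\rho(v)\Delta$, then $P$ is full.*

We remove the vertices one at a time. An elliptic curve lets us shear a polygon by a real amount. We use the shear to make a diagonal vertical, and then slide the chords.

For a non-negative concave piecewise linear function $f$ on $[0,h]$, let
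$$R(f)=\{(a,b):\ 0\le b\le h,\ 0\le a\le f(b)\}.$$
Call $R(f)$ *steep of height $h$* if all slopes of $f$ are at most $-2$.

**Lemma 8.** *(a) Suppose that $(a_0,0)\in P$ and $P\subset\{0\le b\le(a-a_0)/2\}$. Then $P^*$ is steep, and its height is the length of the longest vertical chord of $P$.*

*(b) If $P$ contains a translate of $\lambda\Delta$, then slides and an element of $GL_2(\mathbb Z)$ turn $P$ into a steep polygon of height at least $\lambda/2$.*

*Proof.* (a) The length $\gamma(a)$ of the vertical chord is concave, vanishes at $a_0$, and has slopes at most $1/2$. As $b$ grows, the left end of the interval $\{\gamma\ge b\}$ moves right at speed at least $2$, while the right end does not move right. The length of this interval is the function defining $P^*$.

(b) The polygon $P^*$ lies in the first quadrant and contains $\lambda\Delta$. Its image under $(a,b)\mapsto(a+2b,b)$ satisfies (a) with $a_0=0$, and has a vertical chord of length $\lambda/2$ at $a=\lambda$. ∎

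**Lemma 9.** *Let $P=R(f)$ be steep of height $2h$, and put $g(b)=2f(2b)$ on $[0,h]$, so that $|R(g)|=|P|$. Let $o$ be a point of an elliptic curve $E$. If $\mathcal M(kP)$ is $(r,n)$-effective, then so is the space*
$$\mathcal E=\bigoplus_{0\le u\le kh}H^0\big(E,\lfloor kg(u/k)\rfloor\,o\big)\,Y^u$$
*of functions on $(E\setminus\{o\})\times\mathbb C$.*

*Proof.* Embed $E\setminus\{o\}$ in $\mathbb C^2$ by a Weierstrass equation $G=0$. Choose a basis of $\mathcal M(kP)$ adapted to the filtration by divisibility by powers of $G$. Its members have the form $G^uF_1$, and for fixed $u$ the restrictions $F_1|_E$ are linearly independent.

The Newton polygon of a product is the sum of the Newton polygons of the factors, and $(0,2)$ is an exponent of $G$. So $(a,b+2u)\in kP$ for every exponent $(a,b)$ of $F_1$. This gives $u\le kh$ and, by steepness, $a\le kf(2u/k)-2b$. The corresponding monomial therefore has a pole at $o$ of order $2a+3b\le kg(u/k)$.

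Near a point of the cubic, use $G$ as one of two local coordinates. Substitute $G=tY$, with $Y$ now a new coordinate, divide $G^uF_1$ by $t^u$, and let $t\to0$. The limits $F_1|_E\,Y^u$ are linearly independent members of $\mathcal E$. ∎

Fix $0<\theta<1$. For $0<\tau<1$, let $E_\tau=\mathbb C^*/\tau^{\mathbb Z}$, and let $o_1,o_2\in E_\tau$ be the classes of $1$ and $\tau^{-\theta}$.

**Lemma 10.** *Let $(A_u,B_u)$ be finitely many pairs of integers with $A_u+B_u\ge1$. Suppose that $\bigoplus_uH^0(E_\tau,A_uo_1+B_uo_2)Y^u$ is $(r,n)$-effective for all $\tau$. Then so is the span of the monomials $X^jY^u$ with*
$$-\theta B_u\le j\le A_u+(1-\theta)B_u.$$

*Proof.* The function $\vartheta(z)=\prod_{i\ge0}(1-\tau^iz)\prod_{i\ge1}(1-\tau^i/z)$ has simple zeros exactly on $\tau^{\mathbb Z}$, and satisfies $\vartheta(\tau z)=-z^{-1}\vartheta(z)$. Drop the index $u$ and put $N=A+B$. The space $H^0(E_\tau,Ao_1+Bo_2)$ consists of the functions
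$$\vartheta(z)^{-A}\,\vartheta(\tau^\theta z)^{-B}\,\psi(z),$$
where $\psi$ is holomorphic on $\mathbb C^*$ and $\psi(\tau z)=(-z)^{-N}\tau^{-\theta B}\psi(z)$. Comparing Laurent coefficients gives the basis
$$\psi_j=\sum_{l\in\mathbb Z}(-1)^{lN}\,\tau^{\,l(j+\theta B)+Nl(l-1)/2}\,z^{j+lN},\qquad 0\le j+\theta B<N.$$

Let $\tau\to0$, working on compact subsets of $0<|z|<1$. Then $\vartheta(z)\to1-z$ and $\vartheta(\tau^\theta z)\to1$. Also $\psi_j\to z^j$, except that $\psi_j\to z^j\pm z^{j+N}$ when $j+\theta B=0$. The limits are linearly independent. Hence the span of the functions $(1-z)^{-A_u}z^jY^u$, with $j$ in the stated range, is effective. Finally substitute $z=tX$, divide by $t^j$, and let $t\to0$. ∎

**Lemma 11.** *Let $P$ be steep, with $v$ vertices and height at least $2^{v-2}$. If $r=|P|$ is an integer, then $P$ is full.*

*Proof.* We use induction on $v$, with the notation of Lemma 9. The height of $P$ is $2h$, so $h\ge2^{v-3}$.

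*The case $v=3$.* Here $g(b)=\beta(1-b/h)$, where $\beta h=r$ and $\beta>h\ge1$. Apply Lemma 9 with $o=o_2$, and then Lemma 10 with $A_u=0$ and $B_u=\lfloor kg(u/k)\rfloor+1$. The resulting exponents lie within distance $1$ of $kP_\theta$, where $P_\theta$ has vertices $(-\theta\beta,0)$, $((1-\theta)\beta,0)$ and $(0,h)$. They therefore lie in a translate of $(k+C)P_\theta$, with $C$ independent of $k$. By Lemma 3, it suffices to find one $\theta$ for which $P_\theta$ is full.

Since $\beta>h$, we can solve $\theta\beta+Nh=r$ with $0<\theta<1$ and $N\in\mathbb Z$. A translation and the shear $(a,b)\mapsto(a+Nb,b)$ take $P_\theta$ to the triangle $Q$ with vertices $(0,0),(\beta,0),(r,h)$. As $r\ge\beta$, the triangle $Q^*$ has vertices $(0,0),(r,0),(0,1)$.

This last triangle is full. Indeed, let a nonzero $F\in\mathcal M(kQ^*)$ have multiplicity at least $n>k$ at $r$ distinct points of the line $Y=0$. Write $F=Y^uF_1$ with $F_1(X,0)\ne0$. Then $F_1(X,0)$ has degree at most $r(k-u)$ and has $r$ zeros of order at least $n-u$, which is impossible.

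*The case $v\ge4$.* Choose an integer $r_1\in[2h^2,3h^2]$. Put $\beta=r_1/h$ and $\ell(b)=\beta(1-b/h)$. The triangle $R(\ell)$ is steep of height $h\ge2$, so it is full by the first case. The function $\varphi=g-\ell$ is non-negative and has slopes at most $-8+3=-5$. The polygon $R(\varphi)$ has $v$ vertices, and $|R(\varphi)|=r-r_1$.

Suppose that $\mathcal M(kP)$ is $(r,n)$-effective with $n>k$. Take $\mathcal E$ as in Lemma 9, with $E=E_\tau$ and $o=o_1$. Let $z$ be a local coordinate at $o_2$. Let $\mathcal E'\subset\mathcal E$ consist of the functions whose Taylor series in $(z,Y)$ has no exponent in
$$kR(\ell)=\{(a,u):\ a,u\ge0,\ ha+\beta u\le kr_1\}.$$
We claim that $\mathcal E'$ is $(r-r_1,n)$-effective.

Fix any $r-r_1$ points, and very general $(\xi_i,\eta_i)\in T$ for $1\le i\le r_1$. For small $t>0$, choose $F_t\in\mathcal E$ of norm one, with multiplicity at least $n$ at the fixed points and at the points $(t^h\xi_i,t^\beta\eta_i)$. Along a sequence $t\to0$, we have $F_t\to F_0\ne0$. Write
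$$F_t(t^hX,t^\beta Y)=Q_t+S_t,$$
where $Q_t$ collects the terms with exponents in $kR(\ell)$. The Cauchy estimates give $S_t=o(t^{kr_1})$ on compact sets.

If $F_0\notin\mathcal E'$, then $\|Q_t\|$ is at least a positive constant times $t^{kr_1}$. A limit of $Q_t/\|Q_t\|$ is then a nonzero member of $\mathcal M(kR(\ell))$ with multiplicity at least $n$ at all the $(\xi_i,\eta_i)$. This contradicts Lemma 3(c). So $F_0\in\mathcal E'$, and the claim follows.

Now apply Lemma 10 with $A_u=\lfloor kg(u/k)\rfloor+1$ and $B_u=-\lfloor k\ell(u/k)\rfloor$. The resulting exponents lie within distance $2$ of $kP_\theta$, where
$$P_\theta=\{(a,b):\ 0\le b\le h,\ \ \theta\ell(b)\le a\le\theta\ell(b)+\varphi(b)\}.$$
As before, it suffices to find one $\theta$ for which $P_\theta$ is full.

The polygon $P_\theta$ is an affine image of $R(\varphi)$. Since $v\ge4$, the segment from $(\theta\beta+\varphi(0),0)$ to $(0,h)$ is a diagonal. Since $\beta>h$, we can choose $\theta$ so that $\theta\beta+\varphi(0)=Nh$ with $N\in\mathbb Z$. The shear $(a,b)\mapsto(a+Nb,b)$ then produces a polygon $Q$ in which this diagonal is vertical, of length $h$.

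The two edges of $Q$ at $(\theta\beta,0)$ have slopes $0$ and $h/\varphi(0)\le1/5$. By Lemma 8(a), $Q^*$ is steep of height $h$. It has at most $v-1$ vertices, so it is full by induction. Lemma 4 completes the proof. ∎

*Proof of Proposition 7.* The bound $2^{v-1}$ follows from Lemmas 4, 8(b) and 11.

For the other bound, we show by induction on $j\ge0$ that a steep $P$ is full if $r=|P|$ is an integer, $P$ has at most $4+2^j$ vertices, and its height is $h\ge8\cdot24^j$. Lemma 11 covers polygons with at most five vertices, and so covers $j=0$.

Otherwise let $O=(0,0)$, $A=(\beta,0)$ and $B=(0,h)$ be the vertices on the axes. Among the remaining vertices, choose $Z$ with at most $2^{j-1}$ of them on either side. Cut $P$ along $ZM$, where $M$ travels along the axes from $B$ through $O$ to $A$. Each part has at most $4+2^{j-1}$ vertices.

Since $P\subset[0,\beta]\times[0,h]$, the triangle $OAB$ occupies at least half of $P$. So the value of $|\cdot|$ on one part runs through a subinterval of $[0,r]$ of length at least $r/2$. This subinterval contains $[r/3,r/2]$ or $[r/2,2r/3]$. We can therefore choose $M$ so that both parts have integer values, each at least $r/3\ge\beta h/3$.

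By Lemma 6 with $D=\beta$, both parts contain a translate of $(h/12)\Delta$. They are full by Lemma 8(b) and induction, and $P$ is full by Lemma 5(c).

For a general polygon, take the least $j\ge0$ with $v\le4+2^j$. By Lemma 8(b), it suffices that the polygon contain a translate of $16\cdot24^j\Delta$. Finally, $16\cdot24^j\le16(2v)^5=512v^5$. ∎

## 4. The theorems

**Theorem 12.** *Let $r\ge150\,000$ and $\sqrt r<\mu\le\sqrt{r+1}$. On $X_r$, the class $L(\mu)=\mu H-\sum E_i$ is ample, and*
$$\varepsilon(L(\mu),x)=\sqrt{\mu^2-r}\qquad\text{for every }x\in X_r.$$

Formula (1) follows, since $H$ is nef and $L(\mu)\cdot E_i=1$. For each such $r$, some rational $\mu$ gives an irrational value. Indeed, choose an odd prime modulo which $r$ is a nonzero square. By weak approximation, there is a rational $\mu$ in the interval for which $\mu^2-r$ has valuation one at that prime.

**Theorem 13.** *There is an absolute constant $A$ with the following property. Let $c\ge0$ be an integer and $r\ge A(c+1)^{14}$. Let $p_1,\dots,p_r\in\mathbb P^2$ be distinct points whose field of definition has transcendence degree at least $2r-c$ over $\mathbb Q$. Let $0<m_i\le1$, with $m_i=1$ for all but at most $c$ indices. Then*
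$$\Big(\sum m_i^2\Big)^{1/2}H-\sum m_iE_i$$
*is nef on the blow-up at the $p_i$.*

The configurations of distinct points lying on a curve of given degree, with at least given multiplicities, form a closed set defined over $\mathbb Q$. If these numbers violate Nagata's inequality, Theorem 13 shows that every component of this set has codimension greater than $c$.

Both theorems follow from a third, in which one coordinate of each point is free. Let $\kappa\subset\mathbb C$ be a countable field, and let $U=(U_a)_{a\ge0}$ be polynomials in $\kappa[Y]$ with $U_a(0)=1$. Write $\mathcal M_U(kP)$ for the space with basis
$$U_a(Y)X^aY^b,\qquad (a,b)\in kP\cap\mathbb Z^2.$$

**Theorem 14.** *Let $P\subset[0,D]^2$ be a polygon with at most $v$ vertices and with $|P|=r$. Let $p_i=(X_i,Y_i)\in T$ for $1\le i\le r$. Assume that the $Y_i$ are algebraically independent over $\kappa$, that $\operatorname{trdeg}_\kappa\kappa(p_1,\dots,p_r)\ge2r-c$, and that*
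$$\Big\lfloor\frac{r-c}{c+1}\Big\rfloor\ge4D\,\rho(v+c).\tag{2}$$
*Then, for every $k>0$, no nonzero member of $\mathcal M_U(kP)$ has multiplicity greater than $k$ at all the $p_i$.*

The deductions use the following lemma, where $s_+=\max(s,0)$.

**Lemma 15.** *(a) Blow up finitely many points of the plane, possibly infinitely near, with total exceptional divisors $E_i$. Suppose that $N=dH-\sum m_iE_i$ has $d>0$ and $N^2=0$, and is not nef. Then there are an integer $n$, a real number $0<k<n$, and a plane curve of degree $kd$ whose total transform is at least $n\sum m_iE_i$.*

*(b) Let $d\ge1$, and take at most $d$ pairs $(y_j,m_j)\in\kappa^*\times(0,1]$. Let $F=\sum X^aF_a(Y)$ be a polynomial of degree at most $kd$. Suppose that $F_a$ vanishes at each $y$ to order at least $\sum_{y_j=y}(km_j-a)_+$. Then, for a suitable $U$, we have $F\in\mathcal M_U(kP)$, where*
$$P=\Big\{(a,b):\ a,b\ge0,\ \ a+b+\sum_j(m_j-a)_+\le d\Big\}\subset[0,d]^2.$$
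*The same holds over $\mathbb K$. Moreover $|P|=d^2-\sum m_j^2$, and $P$ has at most $3+\nu$ vertices if the $m_j$ take $\nu$ values.*

*Proof.* (a) Let $C$ be a curve with $N\cdot C<0$. For small $\epsilon>0$, the class $N-\epsilon C$ has positive square and positive degree. It is therefore big, and so is $N$. The big cone is open, so some rational class $d'H-\sum m_i'E_i$ with $0<d'<d$ and $m_i'\ge m_i$ has an effective multiple.

(b) Let $U_a$ be the product of the factors $1-Y/y$, each raised to the prescribed order rounded up. Then $\deg(F_a/U_a)\le kd-a-\sum(km_j-a)_+$. The function $d-a-\sum(m_j-a)_+$ is concave and non-negative on $[0,d]$, which gives the remaining assertions. ∎

*Proof of Theorem 12.* Fix $x\in X_r$, and put $d=\mu$ and $m=\sqrt{\mu^2-r}\in(0,1]$. We show that $L(\mu)-mE_x$ is nef on the blow-up at $x$. This gives the value of the Seshadri constant, and ampleness follows from the Nakai–Moishezon criterion. Suppose that the class is not nef, and take a curve $F=0$ as in Lemma 15(a).

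After renumbering, there are three cases, which we label by an integer $s$.

- $s=0$: the point $x$ lies on no exceptional curve.
- $s=1$: the point $x\in E_1$ is the direction of a line $\Lambda$ containing no other $p_i$.
- $s=2$: the point $x\in E_1$ is the direction of the line $\Lambda=p_1p_2$.

Let $\kappa$ be the algebraic closure of the field of definition of $(x,p_1,\dots,p_s)$. Its transcendence degree is at most $2+s$. So the $\kappa$-Zariski closure $V_0$ of $(p_{s+1},\dots,p_r)$ has codimension at most $2-s$ in $(\mathbb P^2)^{r-s}$.

Let $\Gamma\subset PGL_3$ be the stabilizer of $(x,p_1,\dots,p_s)$. It is connected, and each $p_i$ with $i>s$ has a dense orbit. The closure $V$ of $\Gamma V_0$ is irreducible, has codimension at most $2-s$, and dominates each factor $\mathbb P^2$. The existence of a curve with the degree and multiplicities required of $F$ is a $\Gamma$-invariant closed condition over $\kappa$. We may therefore replace $p=(p_{s+1},\dots,p_r)$ by a $\kappa$-generic point of $V$.

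Next we choose coordinates in which the $Y_i$ are independent. Let $\Omega$ be the conormal space of $V$ at $p$, so that $\dim\Omega\le2$. Since $V$ dominates each factor, every nonzero $\omega=(\omega_i)\in\Omega$ has at least two nonzero components. Each nonzero $\omega_i$ defines a line through $p_i$, with direction $\ker\omega_i$. Let $Z(\omega)$ be the intersection of these lines.

Either $Z(\omega)$ has at most one point, or it is one of the finitely many lines $p_ip_j$. Since $\dim\mathbb P(\Omega)\le1$, the union of all the $Z(\omega)$ lies in a curve. Choose $z\in\mathbb P^2(\mathbb Q)$ outside this curve and outside $\Lambda$. When $s=0$, we take for $\Lambda$ any $\kappa$-line through $x$.

Choose affine coordinates over $\kappa$ in which $\Lambda$ is the axis $X=0$ and the lines $Y=\text{const}$ pass through $z$. Arrange also that $x,p_1,\dots,p_s$ lie over affine points with $Y\ne0$. The other $p_i$ lie in $T$, since each is generic over $\kappa$. Their coordinates $Y_i$ are algebraically independent over $\kappa$. Otherwise some nonzero $\omega=(\lambda_i\,dY_i)$ would lie in $\Omega$, and we would have $z\in Z(\omega)$.

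If $s=0$, then $F_a$ vanishes at the $Y$-coordinate of $x$ to order at least $nm-a$. If $s\ge1$, every monomial $X^a(Y-Y_1)^b$ in the expansion of $F$ at $p_1$ satisfies $a+b\ge n$ and $2a+b\ge n+nm$. As $m\le1$, this gives
$$b\ge(n-a)_++(nm-a)_+.$$
If $s=2$, then $F_a$ also vanishes at $Y_2$ to order at least $n-a$.

In each case Lemma 15(b) applies, with one weight equal to $m$ and $s$ weights equal to $1$. We obtain $F\in\mathcal M_U(kP)$ with $|P|=r-s$. The polygon $P$ has at most $v=4$ vertices if $s=0$, and at most $v=5$ otherwise.

Apply Theorem 14 to the $r-s$ remaining points, with $c=2-s$ and $D=d$. Since $v+c\le6$ and $\rho(6)=32$, condition (2) follows from
$$\Big\lfloor\frac{r-2}3\Big\rfloor\ge128\sqrt{r+1},$$
which holds for $r\ge150\,000$. But $F$ has multiplicity at least $n>k$ at these points, a contradiction. ∎

*Proof of Theorem 13.* Put $d=(\sum m_i^2)^{1/2}$. Choose coordinates over $\mathbb Q$ in which all the $p_i=(X_i,Y_i)$ are affine, and the $Y_i$ are distinct and nonzero. Suppose that the class is not nef, and take $k<n$ from Lemma 15(a).

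We keep the $Y_i$ fixed, and let $\kappa_0$ be the algebraic closure of $\mathbb Q(Y_1,\dots,Y_r)$. Let $Z\subset\mathbb A^r$ be the set of $\xi$ for which some nonzero polynomial of degree at most $kd$ has multiplicity at least $nm_i$ at each $(\xi_i,Y_i)$. This is a closed cone defined over $\kappa_0$. It contains $(X_1,\dots,X_r)$, so it has a component of codimension at most $c$.

*Step 1: relations among the $Y_i$.* For a set $B$ of indices, put $\kappa_B=\mathbb Q(Y_i:i\in B)$ and
$$e(B)=r-\#B-\operatorname{trdeg}_{\kappa_B}\kappa_0\le c.$$
Call a set $J$ of $e(B)$ indices outside $B$ a *cobasis* if the $Y_i$ with $i\notin B\cup J$ are algebraically independent over $\kappa_B$.

Start with $B=\{i:m_i\ne1\}$. Suppose that $e(B)>0$ and that some maximal family of disjoint cobases has fewer than $2c+2$ members. Then the $Y_i$ indexed by their union are dependent over $\kappa_B$. Otherwise they would extend to a transcendence basis, whose complement would be one more disjoint cobasis. Adding this union to $B$ therefore lowers $e(B)$.

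After at most $c$ such additions, we have $\#B\le c+c^2(2c+1)$, and there are $2c+2$ pairwise disjoint cobases. They are empty if $e(B)=0$.

*Step 2: moving the points of $B$ to the axis.* Every component of $Z$ contains the origin. So $Z\cap\{\xi_i=0,\ i\in B\}$ has a component $W$ of codimension at most $c$ in $\mathbb A^{r-\#B}$. Take $\xi\in W(\mathbb C)$ generic over $\kappa_0$, and put $B'=\{i:\xi_i=0\}$.

We have $\#(B'\setminus B)\le c$, so at least $c+2$ of the cobases avoid $B'$. Divide the indices outside $B'$ into $c+2$ groups whose sizes differ by at most one, each containing a cobasis.

*Step 3: separating the groups.* Let $\mathbb G_m^{c+2}$ act on $\mathbb A^{r-\#B}$ by scaling the coordinates of each group. The set $\{\sigma:\sigma\xi\in W\}$ is non-empty and has codimension at most $c$, so its dimension is at least two. Some ratio $\sigma_i/\sigma_j$ is therefore non-constant on one of its components. Hence this set has a $\mathbb K$-point $\sigma$ at which that ratio equals $t$.

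Merge the groups on which $\sigma$ has the same valuation. This gives sets $I_1,\dots,I_l$, with $l\ge2$, and distinct valuations $\lambda_1,\dots,\lambda_l$. For $i\in I_j$, the point $((\sigma\xi)_i,Y_i)$ has valuations $w_j=(\lambda_j,0)$. Let $q_i\in T$ be its pair of leading coefficients.

Each $I_j$ omits a group, hence a cobasis disjoint from $B'$. So the $Y_i$ with $i\in I_j$ are algebraically independent over $\kappa=\kappa_{B'}$. The $\xi_i$ with $i\in I_j$ have transcendence degree at least $\#I_j-c$ over $\kappa_0$. They differ from the first coordinates of the $q_i$ by at most $c+1$ scaling factors. Therefore
$$\operatorname{trdeg}_\kappa\kappa(q_i:i\in I_j)\ge2\,\#I_j-(2c+1).$$

*Step 4: conclusion.* Since $\sigma\xi\in Z(\mathbb K)$, there is a corresponding polynomial $F$ over $\mathbb K$. For $A$ large we have $\#B'\le d$. Lemma 15(b), applied to the points of $B'$, gives $F\in\mathcal M_U(kP)\otimes\mathbb K$. Here $|P|=r-\#B'$, and $P$ has at most $c+4$ vertices.

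Choose cells for the $w_j$ with $|P_j|=\#I_j$. They are cut out by vertical lines, so each has at most $c+6$ vertices. The $U_a$ have complex coefficients and the $w_j$ have second coordinate zero. Consequently, multiplying the coefficient of $X^a$ by $U_a$ commutes with $\operatorname{in}_{w_j}$.

Lemma 5(b) now gives a $j$ with $\operatorname{in}_{w_j}F\in\mathcal M_U(kP_j)$. This polynomial has multiplicity at least $n>k$ at the $q_i$ with $i\in I_j$.

Apply Theorem 14 to $P_j$ and these points, with $2c+1$ in place of $c$. The left side of (2) is at least a positive constant times $r/(c+1)^2$. The right side is at most $2048\sqrt r\,(3c+7)^5$. So (2) holds when $r\ge A(c+1)^{14}$ with $A$ large, and we have a contradiction. ∎

*Proof of Theorem 14.* We may assume that $\kappa$ is algebraically closed. Let $V\subset T^r$ be the $\kappa$-Zariski closure of $p=(p_1,\dots,p_r)$, and let $e\le c$ be its codimension. Suppose that a polynomial with the stated multiplicities exists at $p$. This is a closed condition over $\kappa$, so such a polynomial also exists, over $\mathbb K$, at every $\mathbb K$-point of $V$.

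The projection of $V$ to the $Y$-coordinates is dominant, so its differential is surjective at the generic point $p$. The normal space $T_p(T^r)/T_pV$ is therefore spanned by the classes $\delta_i$ of the vectors $X_i\,\partial/\partial X_i$. Renumber so that $\delta_1,\dots,\delta_e$ form a basis.

Divide the other $r-e$ indices into sets $I_0,\dots,I_e$, each with at least $\lfloor(r-c)/(c+1)\rfloor$ elements. Consider
$$\det\Big(\epsilon_j\delta_j+\sum_{i\in I_j}\delta_i\Big)_{1\le j\le e}.$$
This polynomial has degree at most one in each $\epsilon_j$, and the coefficient of $\epsilon_1\cdots\epsilon_e$ is nonzero. So it is nonzero at some $\epsilon\in\{0,1\}^e$. For $1\le j\le e$, add the index $j$ to $I_j$ if $\epsilon_j=1$, and to $I_0$ otherwise.

We obtain a partition $G_0,\dots,G_e$ of all the indices, such that the sums $\sum_{i\in G_j}\delta_i$ for $1\le j\le e$ form a basis of the normal space. Let
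$$\Phi:\mathbb G_m^e\times V\to T^r$$
multiply the $X$-coordinates in $G_j$ by the $j$-th scalar. Its differential at $(1,p)$ is surjective. Its image therefore contains a dense open set defined over $\kappa$.

Choose complex numbers $\xi_i,\eta_i$ that are algebraically independent over $\kappa$. The $\mathbb K$-point of $T^r$ with coordinates $(\xi_i,t^{j+1}\eta_i)$ for $i\in G_j$ is generic over $\kappa$, so it lies in the image of $\Phi$. Thus there are $\sigma_j\in\mathbb K^*$, with $\sigma_0=1$, such that the points
$$p_i'=(\sigma_j\xi_i,\ t^{j+1}\eta_i),\qquad i\in G_j,$$
form a $\mathbb K$-point of $V$. We do not control the valuations of the $\sigma_j$. Nevertheless, the vectors $w_j=(\operatorname{val}\sigma_j,\ j+1)$ are distinct.

Choose cells for the $w_j$ with $|P_j|=\#G_j$. Each has at most $v+c$ vertices. By Lemma 6 and (2), each contains a translate of $\rho(v+c)\Delta$. So each is full, by Proposition 7.

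Let $F=\sum f_{ab}U_a(Y)X^aY^b$ be a nonzero member of $\mathcal M_U(kP)\otimes\mathbb K$ with multiplicity greater than $k$ at all the $p_i'$. Since $U_a(0)=1$ and the second coordinate of each $w_j$ is positive, $F$ has the same initial forms as $\sum f_{ab}X^aY^b$. By Lemma 5(b), there is a $j$ with $\operatorname{in}_{w_j}F\in\mathcal M(kP_j)$.

After rescaling $X$ by the leading coefficient of $\sigma_j$, this polynomial has multiplicity greater than $k$ at the very general points $(\xi_i,\eta_i)$, $i\in G_j$. This contradicts Lemma 3(c). ∎
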